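\documentclass[11pt, reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{Interval Exchanges, Unit Delays and Embeddings in Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a condition on a permutation, satisfied by permutations of every genus, under which almost every interval exchange transformation is the time-one map of continuum many pairwise non-isomorphic measure preserving flows. Under the same condition almost every interval exchange fails to be simple, its self-joinings form a Poulsen simplex, and its centralizer contains the infinite-dimensional torus. For these permutations this answers Veech's question on simplicity, which Chaika and Eskin had answered for three intervals.
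\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an invertible ergodic transformation of a non-atomic standard probability space $(X,\mu)$. We write $\mathrm{Aut}(X,\mu)$ for the group of invertible measure preserving transformations with the weak topology, and $C(T)$ for the centralizer of $T$ in this group. A {\it flow} is a continuous homomorphism $t\mapsto S_t$ from $\R$ to $\mathrm{Aut}(X,\mu)$. A {\it self-joining} of $T$ is a $T\times T$ invariant probability measure on $X\times X$ whose marginals are $\mu$. We say that $T$
\begin{enumerate}
\item {\it embeds in a flow} if $T=S_1$ for some flow $(S_t)$;
\item is {\it simple} if each ergodic self-joining is either $\mu\times\mu$ or is carried by the graph of an element of $C(T)$;
\item has {\it minimal self-joinings} if it is simple and $C(T)$ consists of the powers of $T$;
\item is {\it prime} if its only invariant sub-$\sigma$-algebras are the trivial one and the full one.
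\end{enumerate}
A transformation with minimal self-joinings has no roots, so it does not embed in a flow.

We study these properties for interval exchanges. Let $\pi=(\pi(1),\dots,\pi(d))$ be an irreducible permutation and let $\lambda$ be a positive probability vector in $\R^d$. The {\it interval exchange} $T_{\lambda,\pi}$ cuts $[0,1)$ into intervals of lengths $\lambda_1,\dots,\lambda_d$ and translates the $i$-th of them to position $\pi(i)$. It preserves Lebesgue measure, and it is ergodic for almost every $\lambda$ (\cite{Ma}, \cite{Ve1}).

By Veech's suspension construction (\cite{Ve1}, see also \cite{Vi}), $T_{\lambda,\pi}$ is the first return map of the vertical flow on a translation surface $M$ to a horizontal segment $I$. The surface has a finite set $Z$ of {\it singularities}. A singularity of cone angle $2\pi(k+1)$ has {\it order} $k$. It is called a {\it zero} if $k>0$ and a {\it marked point} if $k=0$. The segment $I$ starts at a singularity $p$, and its right endpoint is joined by a vertical segment to a singularity $q$.

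These data can be read from $\pi$. The singularities correspond to the cycles of the permutation $\sigma$ of $\{0,\dots,d\}$ given by
$$\sigma(0)=\pi^{-1}(1)-1,\qquad \sigma(\pi^{-1}(d))=d,\qquad \sigma(i)=\pi^{-1}(\pi(i)+1)-1\ \text{ otherwise}.$$
The order of a cycle is one less than the number of its elements in $\{1,\dots,d-1\}$. The cycles of $0$ and of $d$ give $p$ and $q$. The connected component of the stratum containing $M$ also depends only on $\pi$. We call it {\it hyperelliptic} if it becomes a hyperelliptic component in the sense of \cite{KZ} when the marked points are forgotten.

We call $\pi$ {\it split} if $p\neq q$ and at least one of the following holds:
\begin{enumerate}[(a)]
\item one of $p$, $q$ is a marked point;
\item the component is not hyperelliptic, and $\{p,q\}$ is not the set of all zeros of odd order.
\end{enumerate}
For example, $(3,2,1)$ and $(5,2,4,3,1)$ are split. More generally, for $d=2g+1$ the permutation $(d,2,d-1,d-2,\dots,3,1)$ has genus $g$ and satisfies (a). Every permutation of genus at least three with $p\neq q$ and only simple zeros satisfies (b).

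The problem of deciding which transformations have roots or embed in flows goes back at least to Halmos \cite{Ha}. For a transformation that is generic in the sense of Baire category the answer is known. King \cite{Ki2} found roots of all orders, and de la Rue and de Sam Lazaro \cite{RS} found an embedding in a flow. Stepin and Eremenko \cite{SE} showed that the embedding is not unique and that the centralizer contains an infinite-dimensional torus. Ageev proved that the generic transformation is neither prime \cite{Ag1} nor simple \cite{Ag2}. These category arguments give no information about a given finite-dimensional family of maps.

Veech \cite{Ve3} showed that almost every interval exchange is rigid and of rank one, so that its centralizer is uncountable. He asked whether almost every interval exchange is simple (\cite{Ve2}, Question 4.9). There are exchanges of three intervals that are simple \cite{dJ}, and some that have minimal self-joinings \cite{FHZ}. Moreover, a typical interval exchange has no root among interval exchanges \cite{Be}. On the other hand, Chaika and Eskin \cite{CE} proved that almost every exchange of three intervals is not simple, and that its self-joinings form a {\it Poulsen simplex}, that is, a metrizable simplex whose extreme points are dense. They asked what happens for other permutations, and remarked that they did not see how to apply their technique to almost every exchange with a different permutation.

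Our main result is the following. To our knowledge part (i) is new even for three intervals.

\begin{Theorem}[cf. Theorems \ref{flows}, \ref{joinings}, \ref{split}]
\label{main}
Let $\pi$ be a split permutation. For almost every $\lambda$, the transformation $T=T_{\lambda,\pi}$ has the following properties.
\begin{enumerate}[(i)]
\item Every element of $C(T)$ embeds in a flow. The transformation $T$ is the time-one map of continuum many pairwise non-isomorphic flows. In particular it has roots of all orders.
\item $T$ is not simple. The joinings carried by the graphs of the powers of $T$ are dense among all self-joinings, which therefore form a Poulsen simplex.
\item $C(T)$ contains a subgroup isomorphic to $\T^{\N}$, and no non-trivial factor of $T$ is prime.
\end{enumerate}
\end{Theorem}

The permutations that are not split are not covered; we describe them in Section 5.

The proof uses a device resembling the one that del Junco, Rahe and Swanson \cite{JRS} used for Chacon's transformation and that Son \cite{So} used for substitution and tiling systems. In \cite{So} one orbit reads a block $C_n1C_n$ while another reads $C_n00C_n$, so that the second falls behind the first by one step. There the unit delay forces minimal self-joinings. Here we use a unit delay in the opposite direction, to construct elements of the centralizer.

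On a translation surface the delay occurs when two vertical segments pass on opposite sides of a small cluster of singularities that contains exactly one of $p$ and $q$. For three intervals this gives the towers of heights $h$ and $h+1$ of Katok and Stepin \cite{KS}, on which \cite{CE} also relies. We arrange for an orbit to collect $j$ unit delays during a negligible part of a long cycle. Running through half of the cycle then gives an approximate square root of $T^j$ which is closer to the identity than $T^j$ is. Successive corrections turn approximate roots into exact ones. A local surgery carries the construction from the torus to higher genus.

The paper is arranged as follows.

In Section 2 we isolate a property of the weak limits of powers, called the halving property, and deduce from it the statements about flows and joinings.

In Section 3 we give a geometric criterion for the halving property and verify it for the permutation $(3,2,1)$.

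In Section 4 we treat all split permutations and prove Theorem \ref{main}.

In Section 5 we give an application to induced maps and discuss the remaining permutations.

\section{Halving, flows and joinings}

Let $Uf=f\circ T$ be the Koopman operator on $L^2(X,\mu)$. We say that $T$ has the {\it halving property} if for every $j\in\Z$ there are integers $r_k$ such that
\begin{equation}
\label{halving}
U^{r_k}\to\tfrac12(\Id+U^j)\ \text{ weakly},\qquad U^{2r_k}\to U^j\ \text{ strongly}.
\end{equation}
Throughout this section $T$ is ergodic and has the halving property. Then $T$ is weakly mixing. Indeed, if $z$ is an eigenvalue, then (\ref{halving}) with $j=1$ gives $|1+z|=2$, so $z=1$.

Let $G$ be the closure of $\{T^n:n\in\Z\}$ in $\mathrm{Aut}(X,\mu)$. It is an abelian subgroup of $C(T)$, and its elements commute with every element of $C(T)$.

\begin{Theorem}
\label{flows}
\begin{enumerate}[(i)]
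\item Every element of $G$ is the time-one map of a flow contained in $G$.
\item $G$ contains a subgroup isomorphic to $\T^{\N}$.
\item $T$ is the time-one map of continuum many pairwise non-isomorphic flows.
\item No non-trivial factor of $T$ is prime.
\end{enumerate}
\end{Theorem}

Fix an orthonormal basis $(f_i)_{i\geq1}$ of $L^2(X,\mu)$ and put
$$\rho(S)=\Big(\sum_{i\geq1}2^{-i}\|f_i\circ S-f_i\|^2\Big)^{1/2}.$$
Then $\rho(S^{-1})=\rho(S)$ and $\rho(SS')\leq\rho(S)+\rho(S')$. Since $G$ is abelian, $\rho(S'S^{-1})$ is a complete invariant metric for the topology of $G$. The quantity $\rho(S)^2$ is a weakly continuous affine function of the Koopman operator of $S$. Hence (\ref{halving}) implies
\begin{equation}
\label{norm}
\rho(T^{r_k})\to\rho(T^j)/\sqrt2,\qquad \rho(T^{j-2r_k})\to0.
\end{equation}

\begin{Lemma}
\label{root}
Every $S\in G$ has a square root $R\in G$ with $\rho(R)\leq\frac34\rho(S)$.
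\end{Lemma}

\begin{proof}
Approximating by a power of $T$ and using (\ref{norm}), we find for every $S'\in G$ and $\epsilon>0$ an element $R'\in G$ with
$$\rho(R')\leq\rho(S')/\sqrt2+\epsilon,\qquad\rho(S'R'^{-2})\leq\epsilon.$$
We may assume $S\neq\Id$. Put $S_0=S$. Let $R_n$ be the element just described for $S'=S_n$, with $2^{-n}\epsilon$ in place of $\epsilon$, and put $S_{n+1}=S_nR_n^{-2}$. Then $\rho(S_{n+1})\leq2^{-n}\epsilon$ and
$$\sum_{n\geq0}\rho(R_n)\leq\rho(S)/\sqrt2+4\epsilon.$$
Thus $R=\prod_{n\geq0}R_n$ converges in $G$, and $SR^{-2}=\lim S_n=\Id$. As $1/\sqrt2<3/4$, the required bound holds when $\epsilon$ is small.
\end{proof}

\begin{Lemma}
\label{oneparameter}
For every $S\in G$ there is a flow $(S_t)$ in $G$ with $S_1=S$ and $\rho(S_t)\leq4\rho(S)$ for $|t|\leq1$.
\end{Lemma}

\begin{proof}
By Lemma \ref{root} there are $S^{(n)}\in G$ with $S^{(0)}=S$, $(S^{(n+1)})^2=S^{(n)}$ and $\rho(S^{(n)})\leq(3/4)^n\rho(S)$. The rule $m2^{-n}\mapsto(S^{(n)})^m$ defines a homomorphism $t\mapsto S_t$ on the dyadic rationals. If $t$ is dyadic and $|t|\leq2^{-n}$, then the binary expansion of $|t|$ gives
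$$\rho(S_t)\leq\sum_{m\geq n}(3/4)^m\rho(S)=4(3/4)^n\rho(S).$$
So the homomorphism is uniformly continuous. It extends to $\R$ because $G$ is complete.
\end{proof}

\begin{Lemma}
\label{involution}
Let $f\in L^2(X,\mu)$ be non-constant and let $\epsilon>0$. There is $R\in G$ with $R^2=\Id$, $f\circ R\neq f$ and $\rho(R)<\epsilon$.
\end{Lemma}

\begin{proof}
By (\ref{norm}), for each $j\neq0$ there is $r\neq0$ with $\rho(T^r)\leq\frac34\rho(T^j)$. So we can fix $j\neq0$ with $\rho(T^j)<\epsilon/2$. Take $r_k$ as in (\ref{halving}). By Lemma \ref{root} and (\ref{norm}), $T^{j-2r_k}$ has a square root $Q_k\in G$ with $\rho(Q_k)\to0$. Put $R_k=T^{r_k}Q_k$. Then $R_k^2=T^j$, we have $\rho(R_k)<\epsilon/2$ for large $k$, and $f\circ R_k\to\frac12(f+U^jf)$ weakly.

If $f\circ R_k$ were the same for all large $k$, the limit would have norm $\|f\|$. This would give $U^jf=f$, contrary to weak mixing. Hence there are large $k$ and $l$ with $f\circ R_k\neq f\circ R_l$, and we take $R=R_kR_l^{-1}$.
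\end{proof}

\begin{proof}[Proof of Theorem \ref{flows}]
Part (i) is contained in Lemma \ref{oneparameter}.

(ii) The flow that Lemma \ref{oneparameter} attaches to an involution has period $2$. So Lemmas \ref{oneparameter} and \ref{involution} give non-trivial continuous homomorphisms $\phi_n:\T\to G$ with $\rho\circ\phi_n\leq2^{-n}$. The map $(t_n)\mapsto\prod_n\phi_n(t_n)$ is a continuous homomorphism from $\T^{\N}$ onto a compact subgroup $K$ of $G$. The dual of $K$ is a subgroup of a free abelian group of countable rank, hence is free. Therefore $K$ is a torus of finite or countably infinite dimension. It has arbitrarily small non-trivial subgroups, so the dimension is infinite.

(iii) Let $(S_t)$ be a flow in $G$ with $S_1=T$. There are continuum many continuous homomorphisms $\phi:\R/\Z\to K$. They give distinct flows $t\mapsto S_t\phi(t)$ in $G$, each with time-one map $T$. An isomorphism between two of these flows commutes with $T$, hence with all of $G$. So isomorphic flows in this family are equal.

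(iv) Let $\mathcal F$ be a non-trivial invariant $\sigma$-algebra. It is invariant under $G$, and it is non-atomic by weak mixing. Apply Lemma \ref{involution} to a non-constant $\mathcal F$-measurable function. The $R$-invariant sets in $\mathcal F$ form a $T$-invariant $\sigma$-algebra strictly smaller than $\mathcal F$. It is non-trivial, since it contains $A\cup RA$ for any $A\in\mathcal F$ with $0<\mu(A)<1/2$.
\end{proof}

The same conclusions allow us to replace $\R$ by other groups, such as $\R^n$.

\begin{Corollary}
\label{lca}
Let $A$ be a second countable locally compact abelian group, and let $a\in A$ generate an infinite discrete subgroup. There is a faithful continuous measure preserving action of $A$ in which $a$ acts as $T$.
\end{Corollary}

\begin{proof}
Continuous real characters extend from closed subgroups (\cite{HR}, \S24), so there is a continuous homomorphism $\tau:A\to\R$ with $\tau(a)=1$. A countable dense set of characters of $A/\langle a\rangle$ gives a continuous homomorphism $\psi:A\to K\cong\T^{\N}$ with kernel $\langle a\rangle$. With $(S_t)$ as above, let $u\in A$ act as $S_{\tau(u)}\psi(u)$.

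If $u$ acts trivially, then $S_{\tau(u)}\in K$. Were $\tau(u)\neq0$, the whole flow would lie in a compact set and $T$ would have discrete spectrum. So $\tau(u)=0$ and $\psi(u)=\Id$, whence $u=0$.
\end{proof}

We turn to joinings. We identify a self-joining $\nu$ with the operator $J$ determined by $\int f(x)g(y)\,d\nu=\int f\cdot Jg\,d\mu$. With the weak operator topology, the self-joinings form a compact metrizable simplex whose extreme points are the ergodic ones. The operator $U^n$ corresponds to the joining carried by the graph of $T^n$, which is ergodic. Let $\mathcal W$ be the closure of $\{U^n:n\in\Z\}$.

\begin{Theorem}
\label{joinings}
The set $\mathcal W$ is convex, and $T$ is not simple.
\end{Theorem}

The ergodic joining below is obtained by a variant of the inductive construction in \cite{CE}, Section 3.

\begin{proof}
For $a,b\in\Z$, (\ref{halving}) with $j=b-a$ gives $U^{a+r_k}\to\frac12(U^a+U^b)$. Since $\mathcal W$ is closed, it contains the midpoint of any two of its elements, and so it is convex.

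Let $F_1,F_2,\dots$ be the indicator functions of the rectangles formed from a countable generating algebra of $X$. For a self-joining $\nu$ put
$$v_N(\nu,F)=\int\Big(\frac1N\sum_{n<N}F\circ(T\times T)^n\Big)^2d\nu-\Big(\int F\,d\nu\Big)^2.$$
For $F=F_l$ this is continuous in $\nu$, so the set
$$\mathcal O_k=\{\nu:\ \inf_Nv_N(\nu,F_l)<1/k\ \text{ for all }l\leq k\}$$
is open. The number $v_N(\nu,F)$ is at least the variance of the conditional expectation of $F$ on the invariant sets, and it converges to this variance as $N\to\infty$. This has two consequences. First, every element of $\bigcap_k\mathcal O_k$ is ergodic. Second, a finite convex combination of ergodic joinings lies in $\mathcal O_k$ provided the integrals of each of $F_1,\dots,F_k$ against these joinings are close enough to one another.

Fix $f$ with $\int f\,d\mu=0$ and $\|f\|=1$, and let $J_0=\frac12(\Id+U)\in\mathcal W$. By weak mixing $0<\|J_0f\|<1$. Put $c=\frac12\min(\|J_0f\|,1-\|J_0f\|)$, and let $B_0$ be the set of all self-joinings. We construct $J_k\in\mathcal W$ and closed neighborhoods $B_k$ of $J_k$ such that
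$$B_k\subset B_{k-1}\cap\mathcal O_k,\qquad\operatorname{diam}B_k<1/k,\qquad\|J_kf-J_{k-1}f\|<2^{-k}c.$$
Given $J_{k-1}$, choose $n_i$ with $U^{n_i}\to J_{k-1}$ weakly. By Mazur's lemma, there are finite convex combinations $J_k$ of arbitrarily late terms of this sequence with $\|J_kf-J_{k-1}f\|<2^{-k}c$. They belong to $\mathcal W$ by convexity. If the terms are late enough, then $J_k$ lies in the interior of $B_{k-1}$, and also in $\mathcal O_k$ by the second consequence above. We can then choose $B_k$.

The limit $J$ of the $J_k$ belongs to every $\mathcal O_k$, so it is ergodic. Also $\|Jf-J_0f\|\leq c$, so $0<\|Jf\|<1$. The product joining sends $f$ to $0$, and a graph joining preserves norms. Hence $J$ is neither.
\end{proof}

\section{The permutation $(3,2,1)$}

The aim of this section is the following theorem. The lemmas leading to it are stated for arbitrary surfaces, since they will be used again in Section 4.

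\begin{Theorem}
\label{three}
Almost every interval exchange with permutation $(3,2,1)$ has the halving property.
\end{Theorem}

\subsection{Return loops}\mbox{}

Let $\cH$ be a connected component of a stratum of translation surfaces of area one with labelled singularities, and let $p\neq q$ be two of the labels. The Teichm\"uller flow $g_t$ multiplies horizontal lengths by $e^t$ and vertical lengths by $e^{-t}$. It is ergodic on $\cH$ for a finite invariant measure in the Lebesgue class of period coordinates (\cite{Ma}, \cite{Ve1}, \cite{Ve4}). Consequently, for almost every $M\in\cH$, the orbit $g_tM$ enters each non-empty open set at arbitrarily large times.

Let $M\in\cH$. A {\it return loop} at $z\in M$ is a closed curve in $M\setminus Z$ made of an upward vertical segment starting at $z$, followed by a horizontal segment of length less than $2$ ending at $z$. For $\gamma\in H_1(M\setminus Z;\Z)$, let $V(M,\gamma)$ be the set of points having a return loop in the class $\gamma$.

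Suppose that $\beta\in H_1(M\setminus Z;\Z)$ vanishes in $H_1(M;\Z)$. Its intersection number with an arc from $p$ to $q$ does not depend on the arc, because two such arcs differ by a cycle in $M$. We call this number the {\it delay} of $\beta$.

For $j\geq1$ and $\epsilon>0$, let $\cU(j,\epsilon)$ be the set of $M\in\cH$ for which there are a class $\gamma$ and a class $\beta$ as above, of delay $\pm j$, such that
$$\area V(M,\gamma)>\tfrac12-\epsilon,\qquad\area V(M,\gamma+\beta)>\tfrac12-\epsilon,\qquad\area V(M,2\gamma+\beta)>1-\epsilon.$$

\begin{Lemma}
\label{open}
The set $\cU(j,\epsilon)$ is open.
\end{Lemma}

\begin{proof}
It suffices to show that $\area V(M,\gamma)$ is lower semicontinuous in period coordinates. The two sides of a return loop are given by the periods of $\gamma$. So the loop at $z$ is unique and can be translated slightly, and $V(M,\gamma)$ is open. Let $C$ be a compact subset of it. The loops at the points of $C$ stay a positive distance away from $Z$.

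If $M_n\to M$, there are homeomorphisms $\psi_n:M\to M_n$ respecting the singularities, affine on the triangles of a fixed triangulation, whose derivatives tend to the identity. For $z\in C$, consider the path in $M_n$ that starts at $\psi_n(z)$ and moves vertically and then horizontally by the periods of $\gamma$ in $M_n$. For large $n$ it is uniformly close to the image under $\psi_n$ of the loop at $z$, and it has the same holonomy. Hence it avoids the singularities, is closed, and is homotopic to that image. Thus $\psi_n(C)\subset V(M_n,\gamma)$ for large $n$, and $\area\psi_n(C)\to\area C$.
\end{proof}

\begin{Lemma}
\label{criterion}
Let $M\in\cH$ have minimal vertical flow. Let $I$ be a horizontal segment starting at $p$, whose right endpoint is joined to $q$ by a vertical segment. Assume that the first return map $T$ of the vertical flow to $I$ is ergodic, and that $g_tM$ enters each $\cU(j,\epsilon)$ at arbitrarily large times. Then $T$ has the halving property.
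\end{Lemma}

\begin{proof}
Let $h$ be the return time to $I$. Up to finitely many segments, $M$ is the union of the open rectangles $\{(x,s):x\in I_i,\ 0<s<h(x)\}$, where the $I_i$ are the intervals exchanged by $T$. In particular $\int_Ih\,dx=1$. Let $\ell$ be the arc from $p$ to $q$ formed by $I$ and the given vertical segment. Write $\chi(\gamma)$ for the intersection number of $\gamma$ with $\ell$, an upward crossing of $I$ counting as $+1$.

Fix $j\geq1$ and choose $t_k\to\infty$ with $g_{t_k}M\in\cU(j,1/k)$. Let $\gamma_k$ and $\beta_k$ be the corresponding classes, regarded as classes on $M$. After passing to a subsequence, $\chi(\beta_k)=-j'$ for a fixed $j'\in\{j,-j\}$. Put
$$r_k=\chi(\gamma_k),\qquad\delta_k=2e^{-t_k},\qquad E_k(n)=\{x\in I:|T^nx-x|<\delta_k\}.$$

We claim that for every class $\gamma$,
\begin{equation}
\label{areabound}
\int_{E_k(\chi(\gamma))}h\,dx\ \geq\ \area V(g_{t_k}M,\gamma)-O(\delta_k),
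\end{equation}
with a constant depending only on $M$ and $\ell$. Measured in $M$, the horizontal side of a return loop of $g_{t_k}M$ is shorter than $\delta_k$. Discard the points within horizontal distance $\delta_k$ of the vertical sides of the rectangles or of the vertical part of $\ell$; they have area $O(\delta_k)$. Discard also the null set formed by $I$ and by the vertical leaves that meet the vertical part of $\ell$.

Let $z=(x,s)$ be a remaining point of $V(g_{t_k}M,\gamma)$. The vertical side of its loop ends at a point $(x',s)$ of the same rectangle, with $|x'-x|<\delta_k$. The loop meets $\ell$ only where its vertical side crosses $I$, so there are exactly $\chi(\gamma)$ such crossings. Hence $x'=T^{\chi(\gamma)}x$ and $x\in E_k(\chi(\gamma))$. This proves (\ref{areabound}).

Now let
$$E_k^0=E_k(r_k),\qquad E_k^1=E_k(r_k-j'),\qquad E_k^2=E_k(2r_k-j').$$
If $x\in E_k(n)$ is farther than $\delta_k$ from the endpoints of the $I_i$, then $Tx\in E_k(n)$. So every weak limit in $L^2$ of the indicator functions of the sets $E_k^0$, $E_k^1$ or $E_k^2$ is $T$-invariant, hence constant. By (\ref{areabound}) these constants are at least $\frac12$, $\frac12$ and $1$ respectively.

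For $x\in E_k^0\cap E_k^1$, the point $y=T^{r_k}x$ satisfies $|T^{-j'}y-y|<2\delta_k$. Since $T$ is aperiodic, the measure of $E_k^0\cap E_k^1$ tends to $0$. It follows that $1_{E_k^0}$ and $1_{E_k^1}$ both converge weakly to $\frac12$. It also follows that $1_{E_k^0}+1_{E_k^1}$ and $1_{E_k^2}$ converge to $1$ in measure.

For every $f\in L^2(I)$ we have $\sup_n\|1_{E_k(n)}(U^nf-f)\|\to0$. This is clear for uniformly continuous $f$ and follows in general by approximation. Applying it to $f$ and to $U^{j'}f$, we obtain
$$\|U^{r_k}f-1_{E_k^0}f-1_{E_k^1}U^{j'}f\|\to0,\qquad\|U^{2r_k}f-U^{j'}f\|\to0.$$
This gives (\ref{halving}) for $j'$. Taking adjoints gives it for $-j'$, with the sequence $-r_k$. For $j=0$ one takes $r_k=0$.
\end{proof}

For an irreducible permutation $\pi$, let $\cH(\pi)$ be the component containing its suspensions, labelled so that $p$ and $q$ are as in the introduction.

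\begin{Lemma}
\label{ae}
Suppose that $p\neq q$ and that all the sets $\cU(j,\epsilon)\subset\cH(\pi)$ are non-empty. Then $T_{\lambda,\pi}$ has the halving property for almost every $\lambda$.
\end{Lemma}

\begin{proof}
The suspensions of $T_{\lambda,\pi}$ are parametrized by vectors $\tau$ in an open cone, and the pairs $(\lambda,\tau)$ are period coordinates (\cite{Ve1}, \cite{Vi}). Rescaling $\lambda$ or $\tau$ only moves the area-one normalization of the surface along its $g_t$ orbit. By Lemma \ref{open}, ergodicity of $g_t$ and Fubini's theorem, almost every $\lambda$ has a suspension whose orbit enters each $\cU(j,1/k)$ at arbitrarily large times. For almost every $\lambda$ the map $T_{\lambda,\pi}$ is also minimal and ergodic. So Lemma \ref{criterion} applies.
\end{proof}

\subsection{A torus with two clusters}\mbox{}

Let $Y$ be a flat torus of area one, and let $D_1,D_2\subset Y$ be disjoint closed discs. We call $M\in\cH$ a {\it modification} of $Y$ in $D_1$ and $D_2$ if $M$ contains disjoint compact subsurfaces $M_1$ and $M_2$ such that
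\begin{enumerate}
\item $M\setminus(M_1\cup M_2)$ is translation isomorphic to $Y\setminus(D_1\cup D_2)$, with $\partial M_i$ corresponding to $\partial D_i$;
\item $Z\subset M_1\cup M_2$, with $p\in M_1$ and $q\in M_2$.
\end{enumerate}
The simplest example is $Y$ itself with the centers of the discs marked.

\begin{Lemma}
\label{model}
Given $j\geq1$ and $\epsilon>0$, there are a flat torus $Y$ and discs $D_1,D_2\subset Y$ such that every modification of $Y$ in $D_1$ and $D_2$ belongs to $\cU(j,\epsilon)$.
\end{Lemma}

\begin{proof}
Choose $a>j$ with $j/a<\epsilon$, and put $N=2a$. Let $Y$ be the quotient of $\R^2$ by the lattice generated by $(1,0)$ and $(-1/N,1)$. The vertical flow returns to the horizontal circle $\{y=0\}$ after time $1$, as the rotation by $1/N$. Divide this circle into the cells $[i/N,(i+1)/N)$, $i\in\Z/N\Z$. Let $L$ be the segment from $(0,0)$ to $(j/N,0)$, which covers the cells $0,\dots,j-1$. Let $D_1$ and $D_2$ be the discs of radius $\eta$ about the endpoints of $L$, where $2(N+1)\eta<\epsilon/2$. Put $Y'=Y\setminus(D_1\cup D_2)$.

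Call $z=(x,y)$ {\it regular} if $\eta<y<1-\eta$ and $x$ is farther than $\eta$ from $\frac1N\Z$. The other points have area less than $\epsilon/2$. For regular $z$ and $1\leq m\leq N$, the vertical segment of length $m$ from $z$ ends at $(x+m/N,y)$. Closing it with the horizontal segment of length $m/N$ gives a return loop $\gamma_{z,m}$ in $Y'$. Its class in $H_1(Y)$ is $m(-1/N,1)$. If $x$ lies in the cell $i$, then the loop crosses the circle $\{y=0\}$ in the cells $i+1,\dots,i+m$. Let $n(z,m)$ be the number of these crossings that lie on $L$.

The kernel of $H_1(Y')\to H_1(Y)$ is generated by the class $b$ of a loop around $D_1$. We orient it so that its intersection number with $L$ is $+1$, upward crossings being positive. Fix a loop $\gamma_1=\gamma_{z_1,1}$ that misses $L$. Comparing classes in $H_1(Y)$ and intersection numbers with $L$, we get
$$[\gamma_{z,m}]=m[\gamma_1]+n(z,m)\,b\qquad\text{in }H_1(Y').$$

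For $m=a$, we have $n(z,a)=0$ for $a-j+1$ of the $N$ cells, and $n(z,a)=j$ for another $a-j+1$ of them. For $m=N$, we have $n(z,N)=j$ for every cell. Put $\gamma=a[\gamma_1]$ and $\beta=jb$. Then the classes $\gamma$ and $\gamma+\beta$ are each realized by return loops in $Y'$ on a set of area more than $\frac12-\epsilon$. The class $2\gamma+\beta$ is realized on a set of area more than $1-\epsilon$.

All these loops, and the relations between their classes, persist in a modification $M$, because $Y'$ embeds in $M\setminus Z$. In $M$ the loop $b$ bounds a subsurface that contains $p$ and not $q$. So $b$ vanishes in $H_1(M)$ and has delay $\pm1$, and $\beta$ has delay $\pm j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
For $\pi=(3,2,1)$, the component $\cH(\pi)$ is the space of flat tori with two distinct marked points $p$ and $q$. Marking the centers of the discs in Lemma \ref{model} gives an element of $\cU(j,\epsilon)$. Now apply Lemma \ref{ae}.
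\end{proof}

\section{Split permutations}

\begin{Theorem}
\label{split}
If $\pi$ is split, then $T_{\lambda,\pi}$ has the halving property for almost every $\lambda$.
\end{Theorem}

Conditions (a) and (b) of the introduction involve only the component $\cH$ and the two labels. We call the triple $(\cH,p,q)$ {\it split} when $p\neq q$ and one of these conditions holds. We use the following known facts.
\begin{enumerate}[(F1)]
\item (\cite{KZ}) In genus at least three, a stratum with a zero of odd order has exactly one non-hyperelliptic component, and so does the stratum with two zeros of order $2$. In a stratum of genus at least three with all orders even, both parities of the spin structure occur, and a non-hyperelliptic component is determined by its parity. A surface in a hyperelliptic component has either one zero, or two zeros that are exchanged by an isometry. Adding marked points does not change the list of components.
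\item (\cite{Bo}) Labelling the singularities does not change the list of components. That is, all labellings of a surface with the same assignment of orders to labels lie in the same component.
\item (\cite{Ra}, \cite{Ve1}) Every component of every stratum contains the suspensions of a permutation with $\pi(1)=d$ and $\pi(d)=1$.
\end{enumerate}

Let $\kappa$ be a permutation of $n\geq1$ symbols. A {\it surgery of type} $\kappa$ on a flat torus consists of cutting along a horizontal slit, dividing each side into $n$ equal segments, and regluing the segments by translations according to $\kappa$. The endpoints of the segments become singularities. For $n=0$ the surgery consists of marking one point.

A surgery does not change the area, and it can be performed inside any disc. The orders of the singularities it creates depend only on $\kappa$. So does the component of the resulting surface, because we can shrink the slit and then deform the torus. We denote this component by $\mathcal C(\kappa)$.

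\begin{Lemma}
\label{oneslit}
Every component of a stratum with at least one singularity equals $\mathcal C(\kappa)$ for some $\kappa$.
\end{Lemma}

\begin{proof}
Take a permutation as in (F3). Suspend it with the side vectors $(1,1)$ for the first interval, $(1,-1)$ for the last, and $(1,0)$ for the others. If $d=2$, this is a torus with one marked point. Otherwise the polygon is a hexagon whose two horizontal sides are each divided into $d-2$ equal segments. Gluing opposite sides by translations would give a torus. The suspension differs from that torus only in that these $d-2$ segments are glued according to a permutation $\kappa$. Its singularities are the endpoints of the segments.
\end{proof}

\begin{Lemma}
\label{twoslits}
Let $(\cH,p,q)$ be split. For every flat torus $Y$ of area one and all disjoint discs $D_1,D_2\subset Y$, the component $\cH$ contains a modification of $Y$ in $D_1$ and $D_2$.
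\end{Lemma}

\begin{proof}
By (F2), it is enough to construct a surface in the correct unlabelled component, with singularities of the orders of $p$ and $q$ in the first and second disc respectively.

Suppose first that one of the two points, say $q$, is a marked point. By Lemma \ref{oneslit}, the component obtained by forgetting $q$ is $\mathcal C(\kappa)$ for some $\kappa$. Perform a surgery of type $\kappa$ in $D_1$ and mark the center of $D_2$. This gives the required surface.

Suppose now that $p$ and $q$ are both zeros, so that (b) holds and the genus is at least three. We partition the singularities into sets $Z_1\ni p$ and $Z_2\ni q$, each of even total order. If $p$ has even order, take $Z_1=\{p\}$. If $p$ has odd order and $q$ has even order, take $Z_2=\{q\}$. If both orders are odd, then by (b) there is a further zero $p'$ of odd order, and we take $Z_1=\{p,p'\}$. Write the total orders as $2g_1$ and $2g_2$, with $g_1,g_2\geq1$.

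By Lemma \ref{oneslit} there are types $\kappa_1$ and $\kappa_2$ which create singularities of the orders in $Z_1$ and in $Z_2$. We may prescribe the component $\mathcal C(\kappa_i)$, whose genus is $g_i+1$. Perform these surgeries in $D_1$ and $D_2$. The resulting surface $M$ lies in the correct stratum.

We take the second slit very short compared with the first. Then $M$ does not lie in a hyperelliptic component. For otherwise $p$ and $q$ would be its only zeros, and an isometry would exchange them. But a neighborhood of the second slit has genus $g_2\geq1$ after the surgery, so there is a non-contractible loop through $q$ of length at most twice the length of that slit. The lengths of the non-contractible loops through $p$ have a positive lower bound that does not depend on the second slit. These two facts are incompatible with the isometry.

If some zero has odd order, or if all orders are even and $g_1=g_2=1$, then (F1) shows that $M$ lies in the correct component. In the remaining case all orders are even and $g_i\geq2$ for some $i$, and we must match the spin parity. Recall from \cite{KZ} that it equals
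$$\sum_l(\operatorname{ind}a_l+1)(\operatorname{ind}b_l+1)\pmod2,$$
where $(a_l,b_l)$ is a symplectic basis of smooth simple closed curves and $\operatorname{ind}$ is the turning number. Choose one pair of curves in $Y\setminus(D_1\cup D_2)$, contributing $1$, and choose the other pairs inside the two modified discs. If $\varphi_i$ is the parity of $\mathcal C(\kappa_i)$, then the $i$-th disc contributes $\varphi_i+1$. So the parity of $M$ is $1+\varphi_1+\varphi_2$. By (F1) both values of $\varphi_i$ are available when $g_i\geq2$. We can therefore give $M$ the parity of $\cH$, and then (F1) shows that $M$ lies in the correct component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
By Lemmas \ref{model} and \ref{twoslits}, all the sets $\cU(j,\epsilon)\subset\cH(\pi)$ are non-empty. Apply Lemma \ref{ae}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For almost every $\lambda$, the transformation $T$ is ergodic and has the halving property, so Theorems \ref{flows} and \ref{joinings} apply.

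Almost every $T$ is also rigid and of rank one, with towers whose levels are intervals (\cite{Ve3}, Theorem 1.4). King's weak closure theorem \cite{Ki1} says that the centralizer of a rank one transformation is the closure of its powers. Thus $C(T)=G$, and Theorem \ref{flows} gives (i) and (iii).

For transformations with such towers, every self-joining is a limit of convex combinations of the operators $U^n$ (\cite{CE}, Section 2, where the result is credited to King). Since $\mathcal W$ is closed and convex, it contains all self-joinings. The joinings $U^n$ are ergodic, so the extreme points of the simplex are dense. Together with Theorem \ref{joinings} this gives (ii).
\end{proof}

\section{Induced maps and the remaining permutations}

Every irreducible permutation gives rise to transformations of the above kind after inducing on a typical interval.

\begin{Theorem}
\label{induced}
Let $\pi$ be any irreducible permutation. For almost every $\lambda$ and almost every $u\in(0,1)$, the first return map of $T_{\lambda,\pi}$ to $[0,u)$ has the halving property. In particular it embeds in a flow and is not simple.
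\end{Theorem}

\begin{proof}
Take a suspension with parameters $(\lambda,\tau)$. Add a marked point $q'$ at a small height $s>0$ above the point $u\in I$. The parameters $(\lambda,\tau,u,s)$ are local period coordinates on a component $\cH'$ with one more marked point, and $(\cH',p,q')$ is split by (a). By Lemmas \ref{open}, \ref{model} and \ref{twoslits}, the sets $\cU(j,\epsilon)$ of this triple are open and non-empty.

As in Lemma \ref{ae}, for almost every $(\lambda,u)$ we can choose $(\tau,s)$ so that the orbit of the surface enters each of these sets at arbitrarily large times. The induced map is ergodic whenever $T_{\lambda,\pi}$ is. Apply Lemma \ref{criterion} to the segment $[0,u)$, and then Theorems \ref{flows} and \ref{joinings}.
\end{proof}

A permutation that is not split falls into one of three classes, and in each of them the construction of Lemma \ref{model} is unavailable.
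\begin{enumerate}
\item We have $p=q$. Then there are no non-zero delays.
\item The points $p$ and $q$ are the only zeros of odd order. The singularities in a modified disc have total order equal to twice its genus, so two such discs cannot separate $p$ from $q$.
\item The points $p$ and $q$ are the two zeros of a hyperelliptic component. A modification could be deformed by shrinking one of its two clusters, and the loop argument in the proof of Lemma \ref{twoslits} would then contradict the symmetry between $p$ and $q$.
\end{enumerate}
These classes contain the permutations $(d,d-1,\dots,1)$ with $d\geq4$. We make no claim here about embeddings or simplicity for them.

\end{document}
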